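\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\id}{\operatorname{id}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dm}{\partial M}
\newcommand{\hM}{\hat M}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Met}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The spinorial $\tau$-invariant]{The spinorial $\tau$-invariant and conformal Dirac eigenvalues with Atiyah-Patodi-Singer boundary conditions}
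\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spinorial $\tau$-invariant of every closed connected spin manifold of dimension at least three. It equals that of the sphere if the $\alpha$-invariant vanishes, and it is zero otherwise. This follows from an approximation theorem for the whole Dirac spectrum in a conformal class, which also holds on compact manifolds with APS boundary conditions.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

John Lott \cite{Lott} found that on a closed spin manifold without harmonic spinors the first Dirac eigenvalue, normalized by the volume, stays away from zero on each conformal class. Ammann \cite{Ammann} extended this to the first positive eigenvalue on any closed spin manifold. The infimum over the class is bounded below in terms of the Yamabe constant \cite{Hijazi}. It never exceeds the value $\frac n2\omega_n^{1/n}$ of the round sphere \cite{Ammann}, \cite{AGHM}, where $\omega_n$ is the volume of the unit $n$-sphere. By taking the supremum over all conformal classes, Ammann and Humbert \cite{AH} obtained an invariant $\tau(M)$ of the spin manifold $M$. It is the spinorial counterpart of the Yamabe invariant $\sigma(M)$, and upper bounds for $\tau(M)$ give upper bounds for $\sigma(M)$. For recent work within a fixed conformal class see, for example, \cite{Martynyuk}, \cite{WeiXu}.

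The $\tau$-invariant of surfaces was computed in \cite{AH}, where it is also shown that $\tau$ does not decrease under $0$-dimensional surgery. The strongest result in higher dimensions is due to Ammann, Dahl and Humbert \cite{ADH-tau}. They proved that $\tau(N)\ge\min\{\tau(M),\Lambda\}$ if $N$ arises from $M$ by surgery of codimension at least two, with a threshold $\Lambda>0$ depending on the dimension. Hence $\tau$ is a spin bordism invariant below $\Lambda$. Ammann and Gro{\ss}e \cite{AG} gave explicit lower bounds for such thresholds. To our knowledge the value of $\tau$ has remained unknown even for $T^3$ and $\RR P^3$, and it has been an open problem whether any value strictly between $0$ and $\tau(S^n)$ occurs.

In this paper we solve this problem. For every closed connected spin manifold of dimension $n\ge3$ we prove that
\[
\tau(M)\;=\;\begin{cases}\frac n2\,\omega_n^{1/n}&\text{if }\alpha(M)=0,\\[2pt] 0&\text{if }\alpha(M)\ne0,\end{cases}
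\]
where $\alpha(M)\in KO_n$ is the Clifford-linear index of the Dirac operator. In fact, if $\alpha(M)=0$, we construct conformal classes in which \emph{every} metric has nearly the same Dirac spectrum as some conformally round metric on $S^n$. We also determine the analogues of $\tau$ for all higher eigenvalues in terms of the sphere, with no condition on $\alpha(M)$, and we allow a boundary with the Atiyah-Patodi-Singer (APS) condition.

Our proof has some features in common with the way Shi \cite{Shi} computes the index of a Callias-type operator with APS boundary condition. There one works with Dirac operators perturbed by a potential, so that the structures can be deformed separately. One passes between the boundary condition and a cylindrical end, splits the problem into pieces, and makes one piece vanish by the choice of a parameter. We split the Green operator rather than the index. The splitting is then only asymptotic, and its proof is a form of the concentration-compactness method of Lions \cite{Lions}. It produces one global piece and several Euclidean ones. Our main new ingredient serves to remove the global piece. This is a rapid oscillation of the principal symbol, which leaves the global piece unchanged in the limit but increases the volume. At the end we absorb the potential into the metric by spirals in the manner of Nash \cite{Nash}. That a helical perturbation of the flat $3$-torus shifts its Dirac eigenvalues was shown in \cite{DLV}.

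Section \ref{S:setting} fixes the setting and describes how the Dirac operator depends on the metric. Section \ref{S:prelim} introduces operators with potential and compares their inverses with the Euclidean one. In Section \ref{S:main} we state the main result, Theorem \ref{T:main}, and deduce the value of $\tau$. Section \ref{S:proof} contains the proof of the theorem.

\section{Spin manifolds with compact boundary}\label{S:setting}

\subsection{Setting}

Let $M$ be a compact connected spin manifold of dimension $n\ge3$, whose boundary $\dm$ may be empty. Fix a metric $g_0$ which is a product near $\dm$, and let $\Met$ be the set of metrics that agree with $g_0$ on some neighborhood of $\dm$. If $M$ is closed, $\Met$ contains all metrics.

We write $D_g$ for the Dirac operator on complex spinors, $dV$ for the volume element and $c(\cdot)$ for Clifford multiplication. Real $1$-forms act by skew-Hermitian maps and real $3$-forms by Hermitian maps. Throughout,
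\[
p\;=\;\frac{2n}{n+1},\qquad q\;=\;\frac{2n}{n-1}.
\]
These exponents are dual, and $W^{1,p}\subset L^q$. On compact sets $W^{1,p}$ embeds compactly into $L^p$ and $L^2$. The letter $C$ denotes constants that may depend on the geometric data, but not on the running index $j$.

\subsection{The APS boundary condition}

Near $\dm$ we have $D_g=c(dt)(\partial_t+A)$, where $t$ is the distance to $\dm$ and $A$ is a self-adjoint Dirac operator on $\dm$ anti-commuting with $c(dt)$.

\begin{assumption}
If $\dm\ne\emptyset$, then $\ker A=0$.
\end{assumption}

All operators on $M$ are considered on the space of $H^1$-spinors whose boundary values lie in the negative spectral subspace of $A$. With this APS condition $D_g$ is self-adjoint with compact resolvent, and its eigenspinors are smooth \cite{APS}, \cite{BB}. For $k\ge1$ let $\lambda_k(g)$ and $\lambda_{-k}(g)$ be its $k$-th positive and $k$-th negative eigenvalue, counted with multiplicity. Set
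\[
r\;:=\;\min_{g\in\Met}\dim\ker D_g .
\]
For closed $M$ we have $r=0$ if and only if $\alpha(M)=0$. One direction is the index theorem (see \cite{Hitchin}), and the other is the main result of \cite{ADH-harm}.

\subsection{Change of metric}\label{SS:change}

The \emph{conformal class} $[g]$ consists of the metrics $a^4g$, where $a>0$ is smooth and constant near $\dm$. Multiplication by $a$ preserves the APS condition. By the conformal covariance of the Dirac operator \cite{Hitchin},
\begin{equation}\label{E:conf}
D_{a^4g}\ \text{ is unitarily equivalent to }\ a^{-1}D_g\,a^{-1},\qquad \Vol(a^4g)=\int_Ma^{2n}\,dV .
\end{equation}

Let $e_1,\dots,e_n$ be a local oriented orthonormal frame, and put $\kappa_{ikl}=g([e_i,e_k],e_l)$. In the corresponding spin frame, Koszul's formula gives
\begin{equation}\label{E:local}
D_g=\sum_ic(e_i)\partial_{e_i}+\frac12\sum_{i,k}\kappa_{iki}\,c(e_k)
+\frac14\sum_{i<k<l}(\kappa_{ikl}+\kappa_{kli}+\kappa_{lik})\,c(e_i)c(e_k)c(e_l).
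\end{equation}

Let $B$ be a positive symmetric endomorphism of $TM$, equal to the identity near $\dm$. The metric $g_B:=g(B^{-1}\cdot,B^{-1}\cdot)$ has orthonormal frame $Be_i$ and volume element $(\det B)^{-1}dV$. The map $B$ lifts to an isometry of the spinor bundles \cite{BG}. Multiplying the lift by $(\det B)^{1/2}$ gives a unitary map $U_B$ of $L^2$-spaces, which commutes with multiplication by functions. We put $D_B:=U_B^{-1}D_{g_B}U_B$.

For a symmetric endomorphism $S$ supported in the interior of $M$, the operator
\[
P_S\;:=\;\sum_ic(Se_i)\nabla_{e_i}+\tfrac12\,c(\operatorname{div}S)
\]
is formally self-adjoint. If $f$ is a real function with $S(\nabla f)=0$, then $P_{fS}=fP_S$.

\begin{lemma}\label{L:change}
$D_B=D_g+P_{B-\id}+c(\Theta_B)$ for a real $3$-form $\Theta_B$ vanishing near $\dm$.
\end{lemma}

\begin{proof}
Apply \eqref{E:local} to the frames $e_i$ and $Be_i$. The operators $D_B$ and $D_g+P_{B-\id}$ have the same first order part, and their difference is Clifford multiplication by the sum of a real $1$-form and a real $3$-form. The difference is Hermitian, so the $1$-form vanishes.
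\end{proof}

\section{Preliminary results}\label{S:prelim}

\subsection{Dirac operators with potential}

\begin{definition}
A \emph{Dirac operator with potential} is an operator
\[
T\;=\;D_g+c(H)+R .
\]
Here $g\in\Met$, $H$ is a smooth real $3$-form vanishing near $\dm$, and $R$ is a self-adjoint operator of finite rank on $L^2(M)$ whose range consists of smooth spinors. We call $T$ \emph{admissible} if it is invertible and $R$ has rank at most $r$.
\end{definition}

Admissible operators exist: take a metric with $\dim\ker D_g=r$ and add to $D_g$ the orthogonal projection onto its kernel. If $r=0$, an admissible operator has $R=0$.

\subsection{Attaching a cylindrical end}

As in \cite{APS} and \cite[Section 5]{Shi}, we exchange the boundary condition for a cylinder. Put
\[
\hM\;:=\;M\cup_{\dm}\big(\dm\times(-\infty,0]\big),
\]
and let $M'$ be a compact neighborhood of $M$ in $\hM$. If $M$ is closed, then $\hM=M'=M$. Functions and spinors on $M$ are extended by zero, and $\|\cdot\|_s$ is the norm of $L^s(\hM)$.

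\begin{lemma}\label{L:cyl}
Let $T$ be the sum of a Dirac operator with potential and a formally self-adjoint first order operator supported in the interior of $M$, and suppose that its differential part is elliptic. Then $T$ is invertible under the APS condition if and only if its extension $T:W^{1,p}(\hM)\to L^p(\hM)$ is injective. In this case the extension has a bounded inverse $G$, and $\one_MG\one_M$ is the inverse of $T$ on $L^2(M)$.
\end{lemma}

\begin{proof}
On the end $T=c(dt)(\partial_t+A)$, and $A+i\xi$ is invertible for all real $\xi$. An elliptic operator which is translation invariant on the end and has this property is Fredholm from $W^{1,p}$ to $L^p$ \cite{LM}. Its cokernel is the space of $L^q$-solutions of $T\psi=0$.

A solution in $L^p$ or $L^q$ is locally $H^1$. Its expansion on the end involves only the negative eigenvalues of $A$, so its restriction to $M$ satisfies the APS condition. Conversely, an $H^1$-spinor on $M$ satisfying the APS condition extends uniquely, by $e^{-tA}$, to an exponentially decaying $H^1$-spinor that is harmonic on the end. Thus the kernel and the cokernel on $\hM$ are both isomorphic to the kernel on $M$. The same extension gives the last assertion.
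\end{proof}

We write $\|G\|_{p,q}$ for the norm of $G:L^p(\hM)\to L^q(\hM)$.

\subsection{Local estimates}

Let $D_E$ be the Dirac operator of $\RR^n$ and $G_E$ the convolution with its fundamental solution, which is homogeneous of degree $1-n$. The maps $G_E:L^p\to L^q$ and $\partial G_E:L^p\to L^p$ are bounded, by the Hardy-Littlewood-Sobolev and Calder\'on-Zygmund inequalities.

An \emph{$\eta$-flat chart} is a coordinate ball in $\hM$ on which $dV=dx$, together with an oriented orthonormal frame satisfying $\sum_i|e_i-\partial_i|\le\eta$. Every point is the center of such a chart: start from normal coordinates, replace $x^1$ by the $x^1$-integral of the volume density, and shrink the ball. In such a chart we identify spinors isometrically with Euclidean spinors. By \eqref{E:local},
\begin{equation}\label{E:flat}
|(D_g-D_E)\psi|\;\le\;\eta|\partial\psi|+C|\psi| .
\end{equation}

\begin{lemma}\label{L:est}
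There is a constant $c_n\ge\max\{1,\|\partial G_E\|_{L^p\to L^p}\}$, depending only on $n$, such that every Dirac operator with potential satisfies
\begin{equation}\label{E:est}
\|\nabla\psi\|_{L^p(M)}+\|\psi\|_{L^q(M)}\;\le\;c_n\|T\psi\|_p+C\|\psi\|_{L^p(M')},\qquad\psi\in W^{1,p}(\hM).
\end{equation}
\end{lemma}

\begin{proof}
For compactly supported $u$ on $\RR^n$, the norms $\|\partial u\|_p$ and $\|u\|_q$ are bounded by a dimensional constant times $\|D_Eu\|_p$. By \eqref{E:flat}, if $\eta$ is below a dimensional bound and $u$ is supported in an $\eta$-flat chart, then $\|\nabla u\|_p+\|u\|_q\le c\|D_gu\|_p+C\|u\|_p$ with $c$ depending only on $n$.

Apply this to $u=\chi_i\psi$, where the $\chi_i\ge0$ are finitely many $C^1$-functions supported in such charts in $M'$, with $\sum\chi_i^p\le1$ everywhere and equality on $M$. Then sum the $p$-th powers, using $\|\psi\|^p_{L^q(M)}\le\sum\|\chi_i\psi\|_q^p$. The derivatives of the $\chi_i$ and the terms $c(H)$ and $R$ only affect $C$.
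\end{proof}

\subsection{Weights and the Euclidean model}

Let $K$ be a compact self-adjoint operator. For $k\ge1$ let $\mu_k(K)$ be its $k$-th largest positive eigenvalue, or $0$ if there are fewer than $k$ of them. Put $\mu_{-k}(K):=\mu_k(-K)$. For two such operators, possibly on different spaces, define
\[
d(K,K')\;:=\;\sup_{k\ne0}|\mu_k(K)-\mu_k(K')| .
\]
By the min-max principle, $d(K,K')\le\|K-K'\|$ when the spaces agree. For $k\ge1$, with $\mu_0:=\infty$, we have $\mu_k(K\oplus L)=\max_{0\le i\le k}\min\{\mu_i(K),\mu_{k-i}(L)\}$. Hence
\begin{equation}\label{E:dsum}
d(K\oplus L,K'\oplus L')\;\le\;\max\{d(K,K'),\,d(L,L')\}.
\end{equation}

A \emph{weight} on $M$ or on $\RR^n$ is a nonnegative function in $L^{2n}$. It multiplies $L^2$ into $L^p$ and $L^q$ into $L^2$. So for $G$ as in Lemma \ref{L:cyl}, or for $G=G_E$, the operator $aGa$ is bounded and self-adjoint on $L^2$, and
\begin{equation}\label{E:holder}
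\|aGa-bGb\|\;\le\;\|G\|_{p,q}\,\|a-b\|_{2n}\big(\|a\|_{2n}+\|b\|_{2n}\big).
\end{equation}
It is compact, because this is true for bounded weights with compact support. For $v\ge0$ we set
\[
\rho(K,v)\;:=\;\inf\Big\{d(K,bG_Eb)\;:\;b\text{ is a weight on }\RR^n,\ \int b^{2n}\,dx\le v\Big\}.
\]

Call a metric $h$ on $S^n$ \emph{conformally round} if it is conformal to the standard one. Under stereographic projection $h=b^4|dx|^2$, and $D_h^{-1}$ is unitarily equivalent to $bG_Eb$. Indeed, $G_E$ maps compactly supported smooth spinors to spinors of order $|x|^{1-n}$. These correspond to bounded spinors on $S^n$, whose singularity at the pole is removable. The weights $b$ arising in this way are dense, so
\begin{equation}\label{E:sphere}
\rho(K,1)\;=\;\inf\{d(K,D_h^{-1})\;:\;h\text{ is conformally round},\ \Vol(h)\le1\}.
\end{equation}

\begin{lemma}\label{L:rho}
The function $\rho$ is nonincreasing in $v$ and has the following properties.
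\begin{enumerate}
\item $\rho(sK,s^nv)=s\rho(K,v)$ for $s>0$.
\item $|\rho(K,v)-\rho(K',v')|\le d(K,K')+\|G_E\|_{p,q}\,|v^{1/n}-v'^{1/n}|$.
\item $\rho(K\oplus K',v+v')\le\max\{\rho(K,v),\rho(K',v')\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two follow by multiplying $b$ by a constant. For the third, take nearly optimal weights $b,b'$, which by \eqref{E:holder} may be assumed bounded with compact support. Translate $b'$ by a large vector $y$. Then $(b+b')G_E(b+b')$ differs from $bG_Eb\oplus b'G_Eb'$ by an operator of norm $O(|y|^{1-n})$. Now use \eqref{E:dsum}.
\end{proof}

\begin{definition}
Let $T$ be invertible as in Lemma \ref{L:cyl}, and let $m:M\to[\frac12,1]$ be measurable. The \emph{defect} of $T$ with respect to $m$ is
\[
\delta(T,m)\;:=\;\sup\Big\{\rho(aGa,1)\;:\;a\text{ is a weight on }M,\ \int_Ma^{2n}m^{1-n}dV\le1\Big\}.
\]
We write $\delta(T):=\delta(T,1)$.
\end{definition}

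The defect is finite, since $\delta(T,m)\le\|G\|_{p,q}$. By Lemma \ref{L:rho}(1), for every weight $a$,
\begin{equation}\label{E:scale}
\rho(aGa,v)\;\le\;v^{1/n}\delta(T,m),\qquad\text{where }v=\int_Ma^{2n}m^{1-n}dV .
\end{equation}
In particular, for a constant $\vartheta\in[\frac12,1]$,
\begin{equation}\label{E:const}
\delta(T,\vartheta)\;\le\;\vartheta^{1-1/n}\,\delta(T).
\end{equation}

\subsection{Cutting into Euclidean pieces}

A sequence of weights $b_j$ is \emph{concentrating} if $\|b_j\|_{2n}\le1$ and the measure of $\{b_j\ne0\}$ tends to zero. In that case, if $\|f_j\|_2\le1$, then $\|b_jf_j\|_p\le1$ and $b_jf_j\to0$ weakly in $L^p$.

\begin{lemma}\label{L:cut}
Let $G$ be the inverse of a Dirac operator with potential $T$. Let $F_1,\dots,F_N\subset\hM$ be disjoint compact sets, each contained in an $\eta$-flat chart. Let $b_j$ be a concentrating sequence vanishing outside $\bigcup F_i$, and regard $b_{ij}:=\one_{F_i}b_j$ as a weight on $\RR^n$. Then
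\[
\limsup_{j\to\infty}\,d\Big(b_jGb_j,\ \bigoplus_ib_{ij}G_Eb_{ij}\Big)\;\le\;c_n\|G\|_{p,q}\,\eta .
\]
\end{lemma}

\begin{proof}
Choose cutoff functions $0\le\chi_i\le1$ with disjoint supports in the respective charts and with $\chi_i=1$ on $F_i$. Let $\|f_j\|_2\le1$, and put
\[
\phi_{ij}=b_{ij}f_j,\qquad\psi_j=\sum_i\chi_i\,G_E\phi_{ij}.
\]
Since $\phi_{ij}\to0$ weakly in $L^p$, the Rellich theorem gives $G_E\phi_{ij}\to0$ in $L^p_{\rm loc}$. Hence
\[
T\psi_j-b_jf_j\;=\;\sum_i\chi_i(D_g-D_E)G_E\phi_{ij}+o(1)\quad\text{in }L^p .
\]
By \eqref{E:flat} and the disjointness of the supports, the right-hand side has norm at most $c_n\eta+o(1)$. Applying $b_jG$, we get
\[
\Big\|\sum_ib_{ij}G_Eb_{ij}f_j-b_jGb_jf_j\Big\|_2\;\le\;c_n\|G\|_{p,q}\,\eta+o(1).
\]
The sequence $f_j$ was arbitrary, so the same bound holds in operator norm.
\end{proof}

\section{Conformal Dirac eigenvalues with APS boundary conditions}\label{S:main}

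\subsection{The approximation theorem}

The following is our main result.

\begin{theorem}\label{T:main}
Let $M$ be as in Section \ref{S:setting} and let $\varepsilon>0$. There is a metric $g\in\Met$ with $\dim\ker D_g=r$ and the following property. For every $\tilde g\in[g]$ with $\Vol(\tilde g)\le1$ there is a conformally round metric $h$ on $S^n$ with $\Vol(h)\le1$ such that
\begin{equation}\label{E:main1}
\frac1{|\lambda_k(\tilde g)|}\;<\;\frac1{|\lambda_k(h)|}+\varepsilon\qquad\text{for all }k\ne0 .
\end{equation}
If $r=0$, then moreover
\begin{equation}\label{E:main2}
\Big|\frac1{\lambda_k(\tilde g)}-\frac1{\lambda_k(h)}\Big|\;<\;\varepsilon\qquad\text{for all }k\ne0 .
\end{equation}
\end{theorem}

The proof is given in Section \ref{S:proof} and goes as follows. In view of \eqref{E:conf} and \eqref{E:sphere}, we need an admissible operator with $H=0$ and small defect. An oscillation of the symbol with amplitude $\beta$ multiplies the defect by a factor smaller than one, unless the defect is already $O(\beta)$. So the infimum of the defect over all admissible operators is zero. These oscillations create a potential $H$, which is then absorbed into the metric.

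\subsection{The converse approximation}

The next proposition is the usual insertion of a spherical bubble. For the first eigenvalue on closed manifolds this goes back to \cite{Ammann}, \cite{AGHM}. We include a proof in the form that we need.

\begin{proposition}\label{P:bubble}
Let $g\in\Met$, let $h$ be conformally round with $\Vol(h)\le1$, and let $\varepsilon>0$. Then \eqref{E:main2} holds for some $\tilde g\in[g]$ with $\Vol(\tilde g)\le1$.
\end{proposition}

\begin{proof}
Choose a weight $b\in C_c^\infty(\RR^n)$ with $\|b\|_{2n}<1$ and $d(bG_Eb,D_h^{-1})<\varepsilon/2$. Let $G$ be the inverse of $D_g+\Pi$, where $\Pi$ is the projection onto $\ker D_g$. In an $\eta$-flat chart in the interior of $M$ put $b_j(x)=j^{1/2}b(jx)$. The operator $b_jG_Eb_j$ is unitarily equivalent to $bG_Eb$. The function $a_j:=b_j+\eta$ on $M$ satisfies $\|a_j\|_{2n}\le1$ if $\eta$ is small.

Let $Q_j$ be the projection onto the orthogonal complement of $a_j\ker D_g$. Then $K_j:=Q_ja_jGa_jQ_j$ is the Green operator of $a_j^{-1}D_ga_j^{-1}$. For $\psi\in\ker D_g$ we have
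\[
\|a_j\psi\|_2\ge\eta\|\psi\|_2,\qquad\|\one_{\{b_j\ne0\}}a_j\psi\|_2\le Cj^{(1-n)/2}\|\psi\|_2 .
\]
Therefore $\|Q_jb_jGb_jQ_j-b_jGb_j\|\to0$. By \eqref{E:holder} and Lemma \ref{L:cut}, $\limsup_jd(K_j,bG_Eb)$ is at most $\eta$ times a constant independent of $\eta$. Take $\eta$ small, $j$ large and $\tilde g=a_j^4g$.
\end{proof}

For $k\ne0$ define the \emph{conformal eigenvalue}
\[
\Lambda_k(M,[g])\;:=\;\inf_{\tilde g\in[g]}|\lambda_k(\tilde g)|\Vol(\tilde g)^{1/n},
\]
and let $\Lambda_k(S^n)$ be its value for the round sphere.

\begin{corollary}\label{C:higher}
For every $k\ne0$ we have $\sup_{g\in\Met}\Lambda_k(M,[g])=\Lambda_k(S^n)$. A single sequence of metrics with $\dim\ker D_g=r$ approaches these suprema for all $k$.
\end{corollary}

\begin{proof}
The number $1/\Lambda_k$ is the supremum of $1/|\lambda_k|$ over the metrics of volume at most one in the class. Proposition \ref{P:bubble} gives $1/\Lambda_k(M,[g])\ge1/\Lambda_k(S^n)$ for all $g$. The metric of Theorem \ref{T:main} satisfies $1/\Lambda_k(M,[g])\le1/\Lambda_k(S^n)+\varepsilon$.
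\end{proof}

\subsection{The spinorial $\tau$-invariant}

Let $M$ be closed. Following \cite{AH}, $\tau(M)$ is the supremum, over all conformal classes, of the infimum of the smallest nonnegative Dirac eigenvalue among the metrics of volume one in the class. A class with harmonic spinors contributes $0$, and any other class contributes $\Lambda_1(M,[g])$.

Hijazi's inequality \cite{Hijazi} states that for $n\ge3$ every Dirac eigenvalue satisfies
\begin{equation}\label{E:hijazi}
\lambda^2\Vol(g)^{2/n}\;\ge\;\frac n{4(n-1)}\,Y(M,[g]),
\end{equation}
where $Y$ is the Yamabe constant. The unit sphere has $Y=n(n-1)\omega_n^{2/n}$ and $\lambda_{\pm1}=\pm n/2$, so $\Lambda_{\pm1}(S^n)=\frac n2\omega_n^{1/n}$. Since $r=0$ exactly when $\alpha(M)=0$, Corollary \ref{C:higher} yields the following.

\begin{corollary}\label{C:tau}
Let $M$ be a closed connected spin manifold of dimension $n\ge3$. Then $\tau(M)=\frac n2\omega_n^{1/n}$ if $\alpha(M)=0$, and $\tau(M)=0$ otherwise.
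\end{corollary}

Thus the formula found for surfaces in \cite{AH} holds in every dimension $n\ge2$. For connected manifolds $\tau$ is a spin bordism invariant, with no threshold. If $n\equiv3,5,6,7\pmod8$, then $KO_n=0$, so all closed connected spin $n$-manifolds have the same $\tau$-invariant.

\subsection{Connection with the Yamabe invariant}

By \eqref{E:hijazi}, $\tau(M)^2\ge\frac n{4(n-1)}\sigma(M)$. Corollary \ref{C:tau} shows that this inequality contains exactly two pieces of information, both classical: $\sigma(M)\le\sigma(S^n)$ in general, and $\sigma(M)\le0$ if $\alpha(M)\ne0$. In particular, $T^3$ and $\RR P^3$ have the $\tau$-invariant of $S^3$, whereas $\sigma(T^3)=0$ \cite{GL} and $\sigma(\RR P^3)=2^{-2/3}\sigma(S^3)$ \cite{BN}.

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

\subsection{A splitting theorem for the defect}

We first show that, under a weakly vanishing perturbation, the operators $aGa$ split into a global piece and Euclidean pieces. The truncation in Step 2 is the splitting argument of Kadec and Pe{\l}czy\'nski \cite{KP}.

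\begin{theorem}\label{T:split}
Let $T$ be an invertible Dirac operator with potential, and let $0<\beta\le1/(4c_n)$. Let $P_j$ be formally self-adjoint first order differential operators with smooth coefficients, supported in the interior of $M$. Suppose that for every smooth $\psi$
\begin{equation}\label{E:hyp}
|P_j\psi|\le2\beta|\nabla\psi|+C|\psi|,\qquad P_j\psi\to0\ \text{ weakly in }L^2 ,
\end{equation}
with $C$ independent of $\psi$. Let $m_j:M\to[\frac12,1]$ converge to $m$ weakly-$*$ in $L^\infty$. Then $T_j:=T+P_j$ is invertible for large $j$, and
\[
\limsup_{j\to\infty}\delta(T_j,m_j)\;\le\;\max\{\delta(T,m),\;4c_n^2\beta\}.
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the inverses.} The operator $T_j$ is elliptic because $2\beta<1$. By \eqref{E:est} and \eqref{E:hyp},
\begin{equation}\label{E:estj}
\|\nabla\psi\|_{L^p(M)}\;\le\;2c_n\|T_j\psi\|_p+C\|\psi\|_{L^p(M')} .
\end{equation}
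Since $T$ is invertible and $P_j$ is supported in $M$, it follows that
\begin{equation}\label{E:global}
\|\psi\|_{W^{1,p}(\hM)}\;\le\;C\|T\psi\|_p\;\le\;C\|T_j\psi\|_p+C\|\psi\|_{L^p(M')} .
\end{equation}

If $\psi_j\to\psi$ weakly in $W^{1,p}$, then $P_j\psi_j\to0$ weakly in $L^p$. Indeed, for smooth $\varphi$ we have $(P_j\psi_j,\varphi)=(\psi_j,P_j\varphi)$, where $\psi_j\to\psi$ in $L^1(M)$ and $P_j\varphi\to0$ weakly-$*$ in $L^\infty$.

Suppose that, along a subsequence, $\|\psi_j\|_{W^{1,p}}=1$ and $T_j\psi_j\to0$ in $L^p$. Then every weak limit of $\psi_j$ lies in $\ker T=0$. So $\|\psi_j\|_{L^p(M')}\to0$, which contradicts \eqref{E:global}. By Lemma \ref{L:cyl}, for large $j$ the operators $T_j$ have inverses $G_j$, and these are uniformly bounded from $L^p$ to $W^{1,p}$. Let $G=T^{-1}$, and let $\Gamma$ be a common bound for $\|G\|_{p,q}$ and the $\|G_j\|_{p,q}$. Identifying weak limits as above, we obtain
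\begin{equation}\label{E:weak}
\phi_j\to\phi\text{ weakly in }L^p\ \Longrightarrow\ G_j\phi_j\to G\phi\text{ weakly in }W^{1,p}\text{ and strongly in }L^2(M).
\end{equation}
In particular $\one_M(G_j-G)\one_M\to0$ in the operator norm of $L^2(M)$.

\emph{Step 2: decomposition of the weights.} Pass to a subsequence, and choose weights $a_j$ with $\int a_j^{2n}m_j^{1-n}dV\le1$, such that $\rho(a_jG_ja_j,1)$ converges to the upper limit in the statement. Note that $\|a_j\|_{2n}\le1$. Fix $\eta>0$. We shall pass to further subsequences without comment.

We may assume that $I(\ell):=\lim_j\int_{\{a_j>\ell\}}a_j^{2n}dV$ exists for every positive integer $\ell$. This sequence decreases to a limit $I(\infty)$. Choose $L$ with $I(L)<I(\infty)+\eta^{2n}$, and choose $L_j\to\infty$ so slowly that $\int_{\{a_j>L_j\}}a_j^{2n}dV\to I(\infty)$. For large $j$, the $L^{2n}$-norm of $a_j$ over $\{L<a_j\le L_j\}$ is then less than $\eta$.

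We may also assume that the measures $a_j^{2n}dV$ converge weakly to a measure $\nu$. Cover $M$ by finitely many balls, each relatively compact in an $\eta$-flat chart and bounded by a $\nu$-null sphere. Cut along these spheres and shrink the resulting open pieces. This gives disjoint compact sets $F_i$, each in an $\eta$-flat chart, such that the complement of the union of their interiors has $\nu$-measure less than $\eta^{2n}$. Put
\[
a_j'\;:=\;a_j\one_{\{a_j\le L\}},\qquad a_j''\;:=\;a_j\one_{\{a_j>L_j\}\cap\bigcup F_i},\qquad \hat a_j\;:=\;a_j'+a_j'' .
\]
The sequence $a_j''$ is concentrating, and $\|a_j-\hat a_j\|_{2n}\le2\eta$ for large $j$. By \eqref{E:holder},
\begin{equation}\label{E:discard}
\|a_jG_ja_j-\hat a_jG_j\hat a_j\|\;\le\;4\Gamma\eta .
\end{equation}
Since $a_j'\le L$, \eqref{E:weak} gives $\|a_j'G_ja_j''\|\to0$, and the same holds for the adjoint. The weights $a_j'$ and $a_j''$ live on disjoint sets, so
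\begin{equation}\label{E:block}
d\big(\hat a_jG_j\hat a_j,\ a_j'G_ja_j'\oplus a_j''G_ja_j''\big)\;\to\;0 .
\end{equation}

\emph{Step 3: the global piece.} We may assume that $(a_j')^2\to a^2$ weakly-$*$ in $L^\infty$ for some weight $a$. Write the compact operator $\one_MG\one_M$ as $WJW$, with $W\ge0$ compact and $J$ a self-adjoint involution. By polar decomposition, for any bounded weight $b$ the operator $bGb=(bW)J(bW)^*$ has the same nonzero eigenvalues as
\[
(Wb^2W)^{1/2}\,J\,(Wb^2W)^{1/2}.
\]
Since $W$ is compact, $W(a_j')^2W\to Wa^2W$ in norm. Together with Step 1 this gives
\begin{equation}\label{E:step3}
d(a_j'G_ja_j',\,aGa)\;\to\;0 .
\end{equation}

Next, for every $s\ge0$ Young's inequality gives
\[
(a_j')^{2n}m_j^{1-n}\;\ge\;ns^{n-1}(a_j')^2-(n-1)s^nm_j .
\]
Take for $s$ the bounded function $a^2/m$, integrate, and pass to the limit. We find
\[
v'\;:=\;\int_Ma^{2n}m^{1-n}dV\;\le\;\liminf_j\int_M(a_j')^{2n}m_j^{1-n}dV .
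\]
Put $v_j'':=\int(a_j'')^{2n}dV$. Because $m_j\le1$,
\begin{equation}\label{E:volume}
v'+v_j''\;\le\;1+o(1).
\end{equation}
In particular $v'\le1$, so \eqref{E:scale} and \eqref{E:step3} give
\begin{equation}\label{E:piece1}
\rho(a_j'G_ja_j',v')\;\le\;\delta(T,m)+o(1).
\end{equation}

\emph{Step 4: the Euclidean pieces.} Let $\|f_j\|_2\le1$, $\phi_j=a_j''f_j$ and $\psi_j=G_j\phi_j$. By \eqref{E:weak}, $\psi_j\to0$ weakly in $W^{1,p}$, hence strongly in $L^p(M')$. Then \eqref{E:estj} and \eqref{E:hyp} give
\[
\|P_j\psi_j\|_p\;\le\;4c_n\beta+o(1).
\]
The spinor $\zeta_j:=(G-G_j)\phi_j$ also tends to zero weakly in $W^{1,p}$, and $T\zeta_j=P_j\psi_j$. By \eqref{E:est}, $\|\zeta_j\|_{L^q(M)}\le4c_n^2\beta+o(1)$. Hence
\[
\|a_j''(G-G_j)a_j''\|\;\le\;4c_n^2\beta+o(1).
\]
Now apply Lemma \ref{L:cut} to $a_j''Ga_j''$. The charts preserve volume, so by Lemma \ref{L:rho}(3) the direct sum in that lemma satisfies $\rho(\,\cdot\,,v_j'')=0$. Therefore
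\begin{equation}\label{E:piece2}
\rho(a_j''G_ja_j'',v_j'')\;\le\;4c_n^2\beta+c_n\Gamma\eta+o(1).
\end{equation}

\emph{Step 5: adding the pieces.} Combining \eqref{E:discard}, \eqref{E:block} and \eqref{E:volume}--\eqref{E:piece2} with Lemma \ref{L:rho}, we get
\[
\lim_j\rho(a_jG_ja_j,1)\;\le\;\max\{\delta(T,m),\;4c_n^2\beta+c_n\Gamma\eta\}+4\Gamma\eta .
\]
The number $\Gamma$ does not depend on $\eta$, and $\eta>0$ was arbitrary.
\end{proof}

\subsection{Deformation of the symbol}

Let $\delta_*<\infty$ be the infimum of $\delta(T)$ over all admissible operators $T$, for all metrics in $\Met$.

\begin{proposition}\label{P:zero}
$\delta_*=0$.
\end{proposition}

\begin{proof}
Fix $0<\beta\le1/(4c_n)$ and an admissible operator $T=D_g+c(H)+R$.

Take finitely many disjoint closed coordinate balls in the interior of $M$, and a smooth function $0\le\chi\le1$ supported in their interiors. On each ball let $y$ be one of the coordinates. Since $n\ge3$, we can choose there orthonormal vector fields $e_1,e_2$ tangent to the level sets of $y$. Define
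\[
S\;:=\;\chi\,(e_1\otimes e_1-e_2\otimes e_2),\qquad B_j\;:=\;\id+\beta\cos(jy)\,S .
\]
As $S(\nabla y)=0$, we have
\[
P_j\;:=\;P_{B_j-\id}\;=\;\beta\cos(jy)\,P_S .
\]
These operators satisfy \eqref{E:hyp}, by the Riemann-Lebesgue lemma. The functions
\[
m_j\;:=\;(\det B_j)^{\frac1{n-1}}\;=\;\big(1-\beta^2\chi^2\cos^2(jy)\big)^{\frac1{n-1}}
\]
take values in $[\frac12,1]$ and converge weakly-$*$ to
\[
m_\chi\;:=\;\frac1{2\pi}\int_0^{2\pi}\big(1-\beta^2\chi^2\cos^2s\big)^{\frac1{n-1}}ds .
\]

By Theorem \ref{T:split}, $T_j=T+P_j$ is invertible for large $j$. By Lemma \ref{L:change}, $T_j=D_{B_j}+c(H-\Theta_{B_j})+R$. So $U_{B_j}T_jU_{B_j}^{-1}$ is an admissible operator for the metric $g_{B_j}$. This metric has volume element $m_j^{1-n}dV$, so the defect of that operator is $\delta(T_j,m_j)$. Theorem \ref{T:split} now gives
\begin{equation}\label{E:gain}
\delta_*\;\le\;\max\{\delta(T,m_\chi),\;4c_n^2\beta\}.
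\end{equation}

By the Vitali covering theorem we can choose a sequence of such systems of balls and functions $\chi$ with $\chi\to1$ in measure. Then $m_\chi$ converges in measure, and hence weakly-$*$, to the constant
\[
\vartheta\;:=\;\frac1{2\pi}\int_0^{2\pi}(1-\beta^2\cos^2s)^{\frac1{n-1}}ds\;<\;1 .
\]
Apply Theorem \ref{T:split} again to this sequence, now with zero perturbations. With \eqref{E:gain} and \eqref{E:const} we obtain
\[
\delta_*\;\le\;\max\{\vartheta^{1-1/n}\delta(T),\;4c_n^2\beta\}.
\]
The constant $\vartheta$ depends only on $\beta$ and $n$. Taking the infimum over $T$ gives $\delta_*\le\max\{\vartheta^{1-1/n}\delta_*,4c_n^2\beta\}$, and therefore $\delta_*\le4c_n^2\beta$. Let $\beta\to0$.
\end{proof}

\begin{remark}
In the flat model, $B_j$ is a divergence-free positive symmetric tensor with mean $\id$. The inequality $\vartheta<1$ is then the simplest strict case of Serre's inequality \cite{Serre}, by which the mean of $(\det B)^{1/(n-1)}$ is at most its value at the mean of $B$. That inequality suggested the construction. No such gain is available for $n=2$, where the determinant of a divergence-free tensor is a null Lagrangian.
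\end{remark}

\subsection{Absorbing the potential into the metric}

Call a $3$-form \emph{elementary} if it equals $\pm f^2dx^1\wedge dx^2\wedge dx^3$, for some coordinates on a ball in the interior of $M$ and a smooth real function $f$ with compact support in the ball. This notion does not involve a metric. Every real $3$-form vanishing near $\dm$ is a finite sum of elementary ones. To see this, use a partition of unity $\sum\chi_i^2=1$ on its support, and write each coefficient $w$ as $(w+C)-C$ with $C$ large.

\begin{lemma}\label{L:spiral}
Let $g\in\Met$ and let $H_0$ be elementary. There are positive symmetric endomorphisms $B_j$, equal to the identity outside the support of $H_0$, such that $\det B_j=1$, $B_j\to\id$ uniformly, and all coefficients of $D_{B_j}-D_g-c(H_0)$ tend to zero uniformly.
\end{lemma}

\begin{proof}
By the Gram-Schmidt process there is an oriented orthonormal frame on the ball such that
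\[
dx^3=|dx^3|\,e_3,\qquad H_0=\pm\tfrac12u^2|dx^3|\,e_1\wedge e_2\wedge e_3,
\]
with $u$ smooth and compactly supported. With the same sign, put
\[
\theta=\pm jx^3,\qquad s=j^{-1/2}u,\qquad Z=\begin{pmatrix}\cos\theta&\sin\theta\\ \sin\theta&-\cos\theta\end{pmatrix}.
\]
Let $B_j=e^{sZ}=\cosh s+Z\sinh s$ on the span of $e_1,e_2$, and $B_j=\id$ on its orthogonal complement. Then $\det B_j=1$ and $B_j=\id+O(j^{-1/2})$.

We compute the structure functions $\tilde\kappa_{ikl}=g(B_j^{-1}[B_je_i,B_je_k],e_l)$ of the new frame. We have $B_je_3=e_3$, and $(B_je_i)\theta=0$ for $i\ne3$. All derivatives of $s$ are $O(j^{-1/2})$. So $\tilde\kappa_{ikl}=\kappa_{ikl}+O(j^{-1/2})$, except that for $k,l\in\{1,2\}$
\[
\tilde\kappa_{3kl}=-\tilde\kappa_{k3l}=\kappa_{3kl}+N_{lk}+O(j^{-1/2}),
\]
where, with $Z'=dZ/d\theta$,
\[
N\;=\;e_3(\theta)\,B_j^{-1}\partial_\theta B_j\;=\;e_3(\theta)\big(\sinh s\cosh s\;Z'-\sinh^2s\;ZZ'\big).
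\]
The matrix $Z'$ is symmetric and trace-free, and $ZZ'=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Hence
\[
\operatorname{tr}N=0,\qquad N_{21}-N_{12}=2e_3(\theta)\sinh^2s=\pm2u^2|dx^3|+O(j^{-1}).
\]
In \eqref{E:local}, the matrix $N$ enters the $1$-form term only through its trace. It enters the $3$-form term only as $\frac14(N_{21}-N_{12})\,c(e_1)c(e_2)c(e_3)$, which tends uniformly to $c(H_0)$. All other coefficients change by $O(j^{-1/2})$. Since $\det B_j=1$, the map $U_{B_j}$ is the identity in the two spin frames, and the lemma follows.
\end{proof}

\begin{proposition}\label{P:absorb}
For every admissible $T$ and every $\eta>0$ there is an admissible operator $T'$ with $H=0$ and $\delta(T')<\delta(T)+\eta$.
\end{proposition}

\begin{proof}
We use induction on the number of elementary summands of $H$, for all metrics at once. Write $T=D_g+c(H_0)+c(H_1)+R$, where $H_0$ is elementary and $H_1$ has one summand fewer than $H$. With $B_j$ from Lemma \ref{L:spiral}, consider the following Dirac operator with potential for the metric $g_{B_j}$:
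\[
T_j'\;:=\;D_{g_{B_j}}+c_{g_{B_j}}(H_1)+U_{B_j}RU_{B_j}^{-1}.
\]
Then $U_{B_j}^{-1}T_j'U_{B_j}=D_{B_j}+c(B_j^*H_1)+R$, and this converges to $T$ in the norm of operators $W^{1,p}\to L^p$. So $T_j'$ is admissible for large $j$, and the inverses $G_j$ of the conjugated operators satisfy $\|G_j-G\|_{p,q}\to0$. The metrics $g_{B_j}$ and $g$ have the same volume element. Hence
\[
|\delta(T_j')-\delta(T)|\;\le\;\|G_j-G\|_{p,q}\;\to\;0 .
\]
The $3$-form of $T_j'$ is $H_1$, so the induction hypothesis applies to it.
\end{proof}

\subsection{End of the proof}

By Propositions \ref{P:zero} and \ref{P:absorb}, there is an admissible operator $T=D_g+R$ with $\delta(T)<\varepsilon$. Since $T$ is invertible and $R$ has rank at most $r$, we have $\dim\ker D_g\le r$. By the definition of $r$, equality holds.

Let $\tilde g=a^4g\in[g]$ have volume at most one, and put
\[
\tilde D=a^{-1}D_ga^{-1},\qquad\tilde T=a^{-1}Ta^{-1}.
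\]
By \eqref{E:conf}, $\tilde D$ has the spectrum of $D_{\tilde g}$, and $\tilde T^{-1}=aGa$. By the definition of the defect and \eqref{E:sphere}, there is a conformally round metric $h$ with $\Vol(h)\le1$ and
\begin{equation}\label{E:final}
d(\tilde T^{-1},D_h^{-1})\;<\;\varepsilon .
\end{equation}
If $r=0$, then $\tilde T=\tilde D$, and \eqref{E:final} gives \eqref{E:main2}.

For general $r$, let $k\ge1$ and $\lambda=\lambda_k(\tilde g)$. The eigenspinors of $\tilde D$ with eigenvalues in $[0,\lambda]$ span a space of dimension at least $r+k$. The operator $\tilde T-\tilde D$ has rank at most $r$, so it vanishes on a $k$-dimensional subspace of this space. On that subspace
\[
\|(\tilde T-\tfrac\lambda2)\psi\|_2\;\le\;\tfrac\lambda2\|\psi\|_2 .
\]
Thus $\tilde T$ has at least $k$ eigenvalues in $[0,\lambda]$, and none of them is zero. It follows that $1/\lambda_k(\tilde g)\le\mu_k(\tilde T^{-1})$. The same argument applies to the negative eigenvalues. Together with \eqref{E:final} this gives \eqref{E:main1}, and Theorem \ref{T:main} is proved. \qed

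\end{document}
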